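\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title[Symplectic Calabi--Yau $6$-manifolds with arbitrary Betti numbers]
{Families of symplectic Calabi--Yau $6$-manifolds \\ with arbitrary Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the geography problem for the Betti numbers of simply connected symplectic Calabi--Yau $6$-manifolds: every $b_2\geq 1$ occurs together with every even $b_3$, for infinitely many homotopy types. We also show that every simply connected spin $6$-manifold with $H_2\cong\Z$ whose two characteristic numbers lie in an explicit sector carries infinitely many cohomologous, deformation inequivalent symplectic forms with $c_1=0$. The examples come from a construction that assigns a symplectic manifold to a closed polygon in the K3 lattice.
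\end{abstract}

\maketitle

\section{Introduction}

A closed symplectic manifold is called \emph{Calabi--Yau} if its first Chern class vanishes, and a basic problem is to decide how much this condition says about the underlying manifold. In dimension four it says a great deal: by the work of Bauer \cite{Bauer} and Li \cite{Li}, only finitely many sets of Betti numbers occur. For K\"ahler Calabi--Yau threefolds, Yau has conjectured that there are finitely many topological types. The symplectic problem in dimension six goes back at least to Smith, Thomas and Yau \cite{STY}, and further constructions were given in \cite{Akh, BK}. Fine and Panov found the first simply connected non-K\"ahler example \cite{FP1}. They went on to show that $b_2$ and $b_3$ can be simultaneously large, and that $b_2$ can be large while $b_3=0$ \cite{FP2}.

These results leave open which Betti numbers actually occur, and whether fixing them leaves only finitely many manifolds. To our knowledge it was not known, for instance, whether $b_3$ is bounded when $b_2=1$. The only evident constraints are that $b_2$ is positive and $b_3$ is even. Our first theorem says that there are no others.

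\begin{theorem}\label{main}
Let $b\geq 1$ and $g\geq 0$, and let $G$ be a finite abelian group with at most $16$ generators. There is a simply connected symplectic Calabi--Yau $6$-manifold $M$ with $H_2(M;\Z)\cong\Z^b\oplus G$ and $b_3(M)=2g$. In particular, each pair $(b_2,b_3)=(b,2g)$ is realized by infinitely many homotopy types.
\end{theorem}

When $b_2=1$ we can prescribe the smooth manifold itself. Call two symplectic forms \emph{deformation equivalent} if they are related by a diffeomorphism and a path of symplectic forms.

\begin{theorem}\label{second}
Let $M$ be a closed, oriented, simply connected spin $6$-manifold with $H_2(M;\Z)\cong\Z$. Let $x$ generate $H^2(M;\Z)$, and suppose that the numbers $d=x^3$ and $p=p_1(M)\,x$ satisfy
\[ -2d-756\;\leq\; p\;\leq\; -1304 . \]
Then $M$ carries infinitely many symplectic forms with $[\omega]=x$ and $c_1=0$, no two of which are deformation equivalent.
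\end{theorem}

There is no hypothesis on $b_3$. Both the existence and the non-uniqueness contrast with K\"ahler geometry, where polarized Calabi--Yau threefolds of a given degree form finitely many families \cite{KM}. The use of Gromov--Witten invariants to distinguish symplectic forms on a $6$-manifold is due to Ruan \cite{Ruan}, and a pair of diffeomorphic but deformation inequivalent Calabi--Yau threefolds appears in \cite{Gross}.

One feature of our examples, many singular fibers within a fixed boundary, goes back to the work of Baykur and Van Horn-Morris on Stein fillings \cite{BV}. All singular fibers of a Lefschetz fibration twist the monodromy in the same direction, which suggests that the boundary should limit their number. The observation in \cite{BV} is that it need not: a positive word of any length may equal a single commutator, and the singular fibers are then invisible from the boundary. Something similar happens in dimension six. The fibration is replaced by a one-parameter family of K3 surfaces, and the vanishing cycles by symplectic surfaces $C_t$, one at each singular level. Crossing a singular level subtracts the positive class $C_t$ from an Euler class $e$ in the K3 lattice $L$. The counterpart of the relation in \cite{BV} is
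\begin{equation}\label{comm}
C_1+\dots+C_m=e-\phi(e)=[e,\phi] \qquad\text{in } L\rtimes O(L),
\end{equation}
where $m$ is arbitrary and $\phi$ is induced by a symplectomorphism. Between two fixed ends we can therefore insert as many singular levels as we like, and we can vary the way they are glued. This freedom turns out to control the homology, the characteristic numbers and a Gromov--Witten invariant.

Other ingredients also have precedents. Families of symplectic reductions that return to their starting point were used by McDuff \cite{McD88} with $4$-tori, and by Kotschick \cite{Kot} and Tolman \cite{Tol} with K3 surfaces, to produce non-Hamiltonian circle actions. We rely on Tolman's classification of tame K3 surfaces. Joining two blown-up Fano threefolds along a K3 surface is the construction of Kawamata--Namikawa \cite{KN} and Tyurin \cite{Tyu}. Hashimoto and Sano \cite{HS} twisted such a gluing by automorphisms of infinite order to obtain non-K\"ahler \emph{complex} threefolds with trivial canonical bundle and large $b_2$.

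The paper is arranged as follows. Section~\ref{Prelim} collects the results we quote. In Section~\ref{Polygons} we associate a Calabi--Yau manifold to a polygon in $L$ and compute its invariants. In Section~\ref{Examples} we write down the polygons and prove the two theorems.

\section{Preliminaries}\label{Prelim}

Manifolds are closed, connected and oriented unless we say otherwise. Coefficients are integral, except for the classes of differential forms. We identify homology and cohomology by Poincar\'e duality.

\subsection{Simply connected $6$-manifolds}

\begin{theorem}[Wall \cite{Wall}]\label{wall}
Let $M$ be a simply connected spin $6$-manifold with $H_2(M)\cong\Z$, and let $x$ generate $H^2(M)$. The pair $(M,x)$ is determined up to orientation preserving diffeomorphism by $b_3(M)$, $d=x^3$ and $p=p_1(M)\,x$. Moreover $4d\equiv p \pmod{24}$.
\end{theorem}

We fix a smooth prime Fano threefold $V$ of degree $22$; see \cite{IP}. It is simply connected and has the integral homology groups of $\CP^3$. The group $H^2(V)$ is generated by the very ample class $c_1(V)$, and $c_1(V)^3=22$. A smooth anticanonical divisor in $V$ is a K3 surface.

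\subsection{K3 surfaces and tame forms}

Let $S$ be the smooth manifold underlying a K3 surface. Its Euler characteristic is $24$, its Pontryagin number is $-48$, and
\[ L=H^2(S)\cong U^3\oplus E_8(-1)^2, \]
where $U$ is the hyperbolic plane. Any two primitive embeddings into $L$ of an even lattice of rank at most two differ by an isometry of $L$, and the orthogonal complement contains a copy of $U$ \cite[Chapter I]{BHPV}.

Call an isometry of $L$ \emph{oriented} if it preserves each of the two components of the space of oriented positive $3$-planes in $L\otimes\R$. Reflection in a vector of square $2$ is not oriented. So any isometry can be made oriented without changing its values on two given vectors.

A symplectic form on $S$ is \emph{tame} if it tames the complex structure of some K3 surface on $S$. This is an open condition on closed $2$-forms.

\begin{theorem}[Tolman {\cite[Proposition 2.1]{Tol}}]\label{tolman}
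Every class of positive square in $L\otimes\R$ contains a tame form. If $\sigma_0,\sigma_1$ are tame and $\phi$ is an oriented isometry with $\phi[\sigma_1]=[\sigma_0]$, then $\phi$ is induced by a symplectomorphism $(S,\sigma_0)\to(S,\sigma_1)$.
\end{theorem}

\begin{lemma}\label{curve}
Let $\sigma$ be a tame form with $\xi=[\sigma]\in L$. Let $C\in L$ be primitive, with $C^2\geq-2$ and $\xi\cdot C>0$. Then $C$ is represented by a connected embedded $\sigma$-symplectic surface of genus $C^2/2+1$.
\end{lemma}

\begin{proof}
A positive $3$-plane containing $\xi$ meets $C^\perp$ in a $2$-plane complementary to $\xi$. Perturb this $2$-plane inside $C^\perp$ to a plane $\Pi$ with $\Pi^\perp\cap L=\Z C$, keeping $\Pi+\R\xi$ positive definite. The projection $\hat\xi$ of $\xi$ to $\Pi^\perp$ has positive square, and $\hat\xi\cdot C>0$. By the surjectivity of the refined period map \cite[Chapter VIII]{BHPV}, there is a marked K3 surface with period plane $\Pi$ and K\"ahler class $\hat\xi$. Adding the real part of a holomorphic $2$-form to a K\"ahler form gives a tame form of class $\xi$.

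By Riemann--Roch, $C$ is effective on this surface. Every member of $|C|$ is reduced and irreducible, since $C$ generates the Picard group. Hence $|C|$ is a smooth rational curve, an elliptic pencil or a base point free system, according as $C^2=-2$, $C^2=0$ or $C^2>0$ \cite{Huy}. In each case it has a smooth connected member, which is symplectic for any taming form. Adjust the marking so that it is oriented, keeping $\xi$ and $C$ fixed. Theorem~\ref{tolman} then carries this curve to $(S,\sigma)$.
\end{proof}

\subsection{Inflation and blow-up}

Let $(Z,\Omega)$ be a symplectic $6$-manifold containing $S$ as a symplectic submanifold, with normal Euler class $e=[S]|_S$. The next two lemmas are standard; compare \cite{McD84, McD88, GS}.

\begin{lemma}\label{inflate}
Let $\sigma_t$, $a\leq t\leq a'$, be a smooth path of symplectic forms on $S$ with $\sigma_a=\Omega|_S$ and $[\dot\sigma_t]=e$. Then $\Omega$ deforms through symplectic forms $\Omega_t$ with $\Omega_t|_S=\sigma_t$ and $[\Omega_t]=[\Omega]+(t-a)[S]$.
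\end{lemma}

\begin{proof}
On the normal circle bundle $Y$ of $S$ choose connection forms $\alpha_s$ with $d\alpha_s=\dot\sigma_s$. The form $\sigma_s+ds\wedge\alpha_s$ on $Y\times[a,t]$ is symplectic. Collapsing the circles at both ends gives a symplectic $S^2$-bundle with sections $(S,\sigma_a)$ and $(S,\sigma_t)$, whose normal Euler classes are $-e$ and $e$. Its symplectic sum with $Z$ along the first section is diffeomorphic to $Z$, with the second section in place of $S$.
\end{proof}

\begin{lemma}\label{blowup}
Let $\pi\colon Z'\to Z$ be the blow-up along a symplectic surface $C\subset S$, with exceptional divisor $E$. Identify $S$ with its proper transform. There is a closed $2$-form $\tau$ dual to $E$ such that $\pi^*\Omega'-\theta\tau$ is symplectic on $Z'$ and on $S$ for all closed forms $\Omega'$ near $\Omega$ and all small $\theta>0$.
\end{lemma}

\begin{proof}
Identify a neighborhood of $C$ with a neighborhood of the zero section in a sum of two line bundles, so that $S$ corresponds to the first summand. A split connection defines an almost complex structure there, tamed by $\Omega$ near $C$. Extend it to an $\Omega$-tame $J$ on $Z$ preserving $TS$. Then $J$ lifts to $Z'$. For $\Omega'$ near $\Omega$, the form $\pi^*\Omega'$ is at least $\frac12\pi^*\Omega$ on complex lines. The latter is positive except on the tangent lines to the fibers of $E\to C$, where it vanishes. Choose $\tau$ negative on those lines, and use compactness.
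\end{proof}

The blow-up has the same fundamental group as $Z$. It satisfies $H^2(Z')=H^2(Z)\oplus\Z E$, $H^3(Z')=H^3(Z)\oplus H^1(C)$ and $\chi(Z')=\chi(Z)+\chi(C)$. The proper transform has class $\pi^*[S]-E$ and normal Euler class $e-C$. The formula for the Chern classes of a blow-up \cite{GP} gives
\begin{equation}\label{chern}
c_1(Z')=\pi^*c_1(Z)-E,\qquad p_1(Z')\,\pi^*y=p_1(Z)\,y-3\,y\cdot C \quad\text{for } y\in H^2(Z;\R).
\end{equation}

\subsection{Symplectic sums and Gromov--Witten invariants}\label{sums}

Suppose that $(Z_-,\Omega_-)$ and $(Z_+,\Omega_+)$ contain symplectomorphic copies of $S$ with opposite normal Euler classes. Their symplectic sum $(M,\omega)$ is obtained by removing tubular neighborhoods and gluing along the circle bundle $Y\to S$ \cite{Gompf}. Away from $Y$, the form $\omega$ agrees with $\Omega_\pm$.

If $M$ is Calabi--Yau and $[\omega]$ is integral, let $N(M,\omega)$ be the sum of the genus zero Gromov--Witten invariants of the classes of area one. The sum formula of Li--Ruan \cite{LR} and Ionel--Parker \cite{IoP} expresses $N$ through the relative invariants of $(Z_\pm,S)$. Its terms are indexed by pairs of relative curves which join up to a connected curve of genus zero. Their classes $A_\pm\in H_2(Z_\pm)$ satisfy
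\[ A_-\cdot S=A_+\cdot S=m\geq 0, \]
and their total area is one. The terms with $m=0$ count curves lying on one side only. A term with $m=1$ is the intersection number in $S$ of the two $2$-cycles traced out by the contact points. Relative invariants do not change when $\Omega_\pm$ is deformed through forms for which $S$ is symplectic.

\section{Calabi--Yau manifolds from polygons in the K3 lattice}\label{Polygons}

\subsection{Allowable polygons}

A \emph{polygon} is a sequence $\xi=(\xi_1,\dots,\xi_k)$ in $L$ with $k\geq2$. Put $\xi_0=\xi_{k+1}=0$, and let $\xi(t)$, $0\leq t\leq k+1$, be the piecewise linear interpolation. The \emph{edges} and \emph{corners} of the polygon are
\[ e_t=\xi_{t+1}-\xi_t\quad(0\leq t\leq k),\qquad C_t=e_{t-1}-e_t=2\xi_t-\xi_{t-1}-\xi_{t+1}\quad(1\leq t\leq k). \]

\begin{defn}
A polygon is \emph{allowable} if its edges are nonzero, $\xi_1^2=\xi_k^2=22$, and for $1\leq t\leq k$:
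\begin{enumerate}
\item $\xi_t^2>0$ and $\xi_t\cdot\xi_{t+1}\geq0$;
\item $C_t$ is primitive, $C_t^2\geq-2$, and $\xi_t\cdot C_t>0$.
\end{enumerate}
\end{defn}

Condition (1) implies that $\xi(t)^2>0$ for $0<t<k+1$. Reversing the order of an allowable polygon gives an allowable polygon with the same corners. We write $L_\xi$ for the sublattice generated by the $\xi_t$, and set
\[ P=\sum_t\xi_t^2,\qquad Q=\sum_t\xi_t\cdot\xi_{t+1},\qquad g(\xi)=\sum_t\bigl(\tfrac12C_t^2+1\bigr). \]
Expanding the products gives
\begin{equation}\label{PQ}
3\int_0^{k+1}\xi(t)^2\,dt=2P+Q,\qquad \sum_te_t^2=\sum_t\xi_t\cdot C_t=2(P-Q).
\end{equation}

\subsection{The manifold of a polygon}

Starting from $V$, we inflate along each edge and blow up at each corner.

\begin{proposition}\label{half}
Let $\xi$ be allowable. For $0\leq j\leq k-1$ there are simply connected $6$-manifolds $Z_j\supset S$, and symplectic forms $\Omega_t$ on $Z_j$ for $j<t\leq j+1$, with the following properties.
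\begin{enumerate}
\item $Z_0=V$. For $j\geq1$, $Z_j$ is the blow-up of $(Z_{j-1},\Omega_j)$ along a surface in $S$ of class $C_j$ and genus $\frac12C_j^2+1$, and $\Omega_t$ deforms to the forms of Lemma~\ref{blowup}, keeping $S$ symplectic.
\item $\Omega_t|_S$ is tame, of class $\xi(t)$.
\item $H^2(Z_j)$ has a basis $s_0,\dots,s_j$ with $s_i|_S=e_i$ and $s_j=[S]=c_1(Z_j)$, and
\[ [\Omega_t]=s_0+\dots+s_{j-1}+(t-j)s_j . \]
\item The characteristic numbers are
\[ [\Omega_t]^3=3\int_0^t\xi^2,\qquad p_1(Z_j)[\Omega_t]=\int_0^t(\dot\xi^2-48)-3\sum_{i\leq j}\xi_i\cdot C_i . \]
\end{enumerate}
\end{proposition}

\begin{proof}
Give $V$ a K\"ahler form $\Omega_1$ of class $c_1(V)$, and put $\Omega_t=t\Omega_1$. Vectors of square $22$ are primitive, so they form one orbit under oriented isometries. By Theorem~\ref{tolman}, we may identify an anticanonical divisor with $S$ so that $c_1(V)$ restricts to $\xi_1=e_0$. This gives (1)--(3) for $j=0$.

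Suppose $(Z_{j-1},\Omega_j)$ has been constructed. Lemma~\ref{curve} provides a symplectic surface of class $C_j$. Let $\pi\colon Z_j\to Z_{j-1}$ be the blow-up along it. Pull back the classes $s_i$ for $i<j$, and put $s_j=s_{j-1}-E$. Then $s_j=[S]=c_1(Z_j)$, and $s_j$ restricts to $e_{j-1}-C_j=e_j$. Choose a closed form $\beta$ on $Z_{j-1}$ representing $s_{j-1}$, and for small $\theta>0$ set
\[ \Omega_{j+\theta}=\pi^*(\Omega_j+\theta\beta)-\theta\tau . \]
This form is symplectic by Lemma~\ref{blowup} and has the required class. Its restriction to $S$ is a small perturbation of $\Omega_j|_S$, so it is tame.

To continue along the edge, fix a closed form $\gamma$ on $S$ representing $e_j$. For each $t_*\in[j+\theta,j+1]$ there is a tame form $\sigma_*$ of class $\xi(t_*)$. The forms $\sigma_*+(t-t_*)\gamma$ are tame for $t$ near $t_*$. Finitely many such families cover the interval. At a parameter where two of them overlap, Theorem~\ref{tolman} identifies them by a symplectomorphism acting trivially on $L$. The same applies to the initial form. We obtain a piecewise smooth path of tame forms of classes $\xi(t)$, starting at $\Omega_{j+\theta}|_S$. Lemma~\ref{inflate} now gives $\Omega_t$ for all $t\leq j+1$.

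Along an edge, the derivatives of the two numbers in (4) are $3[\Omega_t]^2[S]=3\xi(t)^2$ and $p_1(Z_j)[S]=e_j^2-48$. At a corner the first number is continuous, and the second jumps by $-3\,\xi_j\cdot C_j$ by \eqref{chern}. Both tend to zero as $t\to0$. This proves (4).
\end{proof}

Fix $1\leq j\leq k-1$. Let $(Z_-,\Omega_-)=(Z_j,\Omega_{j+1/2})$. Let $(Z_+,\Omega_+)$ be obtained in the same way from the reversed polygon, by passing the corners $C_k,\dots,C_{j+1}$ and stopping at the same midpoint. The two restrictions to $S$ are tame of class $\xi(j+\frac12)$, and the normal Euler classes are $e_j$ and $-e_j$. By Theorem~\ref{tolman}, the two copies of $S$ are related by a symplectomorphism acting trivially on $L$. We denote the symplectic sum by $(M_\xi,\omega)$. The statements below hold for all choices made in its construction.

\begin{theorem}\label{topology}
Let $\xi$ be an allowable polygon such that $L/L_\xi$ is finite. Then $M=M_\xi$ is a simply connected symplectic Calabi--Yau manifold, with
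\[ H_2(M)\cong\Z^{k-21}\oplus L/L_\xi,\qquad b_3(M)=2g(\xi). \]
The class $[\omega]$ is integral and primitive, and
\[ [\omega]^3=2P+Q,\qquad p_1(M)[\omega]=-48(k+1)-4(P-Q). \]
\end{theorem}

\begin{proof}
The group $\pi_1(Z_\pm\setminus S)$ is normally generated by a meridian of $S$. The meridian is trivial, because a fiber of the last exceptional divisor meets $S$ once. So $M$ is simply connected.

Since $e_j\neq0$, we have $H^1(Y)=0$. By the Mayer--Vietoris sequence, a class in $H^2(M)$ is therefore determined by its restrictions to the two sides of $Y$, and the same holds with real coefficients. The class $c_1(Z_\pm)=[S]$ vanishes on $Z_\pm\setminus S$. Hence $c_1(M)=0$.

Let $X=Z_-\cup_SZ_+$, and let $c\colon M\to X$ collapse the circle fibers of $Y$. The Leray spectral sequence of $c$ gives an exact sequence
\begin{equation}\label{leray}
H^0(S)\to H^2(X)\to H^2(M)\to H^1(S)=0\to H^3(X)\to H^3(M)\to H^2(S).
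\end{equation}
By Mayer--Vietoris, $H^2(X)$ consists of the pairs of classes on $Z_-$ and $Z_+$ which agree on $S$. The kernel of $c^*$ on $H^2(X)$ is cyclic. It contains the primitive element $([S],-[S])$, whose pullback vanishes on both sides of $Y$, so it is generated by this element.

The basis of $H^2(Z_-)$ restricts to $e_0,\dots,e_j$, and that of $H^2(Z_+)$ restricts to $-e_k,\dots,-e_j$. Adding the two coefficients of $[S]$, we obtain
\[ H^2(M)\cong\Bigl\{(m_0,\dots,m_k)\in\Z^{k+1} : \sum m_te_t=0\Bigr\}. \]
The edges generate $L_\xi$, so this group has rank $k+1-22$. Comparing restrictions to the two sides shows that $[\omega]=c^*([\Omega_-],[\Omega_+])$. This class corresponds to $(1,\dots,1)$, so it is integral and primitive.

Mayer--Vietoris also gives an exact sequence
\[ 0\to L/L_\xi\to H^3(X)\to H^3(Z_-)\oplus H^3(Z_+), \]
whose last term is free. Together with \eqref{leray}, this identifies the torsion of $H^3(M)$, and hence that of $H_2(M)$, with $L/L_\xi$. Next,
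\[ \chi(M)=2\chi(V)+\bigl(2k-2g(\xi)\bigr)-2\chi(S)=2k-40-2g(\xi). \]
Comparing with $\chi(M)=2+2(k-21)-b_3(M)$ gives $b_3(M)=2g(\xi)$.

Finally, identify the two tubular neighborhoods of $S$ in one end of $(Z_-\sqcup Z_+)\times[0,1]$. The result is an oriented cobordism from $Z_-\sqcup Z_+$ to $M$, homotopy equivalent to $X$. The symplectic classes extend over it. Thus $[\omega]^3$ and $p_1(M)[\omega]$ are the sums of the corresponding numbers for $Z_\pm$. Proposition~\ref{half}(4) and \eqref{PQ} give the stated values.
\end{proof}

\subsection{Counting spheres of area one}

\begin{proposition}\label{lines}
For the sum $M_\xi$ formed between the corners $C_j$ and $C_{j+1}$,
\[ N(M_\xi,\omega)=a_-+a_++C_j\cdot C_{j+1}, \]
where $a_\pm$ depends only on $(Z_\pm,S,\Omega_\pm)$ and not on the gluing.
\end{proposition}

\begin{proof}
Use the sum formula of Section~\ref{sums}, and let $a_\pm$ be the totals of the terms with $m=0$. Consider a nonzero term with $m\geq1$. With $\pi\colon Z_-\to Z_{j-1}$ the last blow-up, we have
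\[ [\Omega_-]=\pi^*[\Omega_j]+\tfrac12[S]. \]
By deformation invariance, $A_-$ has positive area for every form $\pi^*\Omega'-\theta\tau$ of Lemma~\ref{blowup}. Letting $\theta\to0$ gives $\Omega'(\pi_*A_-)\geq0$ for all $\Omega'$ near $\Omega_j$. The classes of these forms fill a neighborhood of $[\Omega_j]$, and $H_2(Z_{j-1})$ is free. Therefore $\Omega_-(A_-)\geq m/2$, with equality only if $\pi_*A_-=0$. The same argument applies to $A_+$.

The two areas add up to one. So $m=1$, and $A_\pm$ is the class of a fiber of the last exceptional divisor in $Z_\pm$. For an almost complex structure lifted from the blow-down, the curves in this class are exactly the fibers. They have normal bundle $\mathcal O\oplus\mathcal O(-1)$, so they are regular. Their contact points trace out $C_j$ on one side and $C_{j+1}$ on the other. This term contributes $C_j\cdot C_{j+1}$.
\end{proof}

\section{Calabi--Yau $6$-manifolds with arbitrary Betti numbers}\label{Examples}

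\subsection{Main construction}

The inequalities in the definition of an allowable polygon involve only the products $\xi_s\cdot\xi_t$ with $|s-t|\leq2$. The three hyperbolic planes in $L$ allow us to prescribe all of these products.

Write $L=U^3\oplus R$, where $R=E_8(-1)^2$. Choose standard bases $(u_i,v_i)$ of the three hyperbolic planes, indexed for convenience by $i=3,4,5$. Let $W=\langle v_3,v_4,v_5\rangle$. Define $u_t$ for all $t\in\Z$ by $u_{t+3}=-u_t$. Pairing with any three consecutive $u_t$ gives an isomorphism $W\cong\Z^3$. Say that a vector has \emph{type} $t$ if it lies in $u_t+W+R$.

\begin{lemma}\label{extend}
Let $\epsilon=\pm1$, and let $z'$ and $z''$ have types $t+\epsilon$ and $t+2\epsilon$. Let $r\in R$, let $\lambda$ and $\nu$ be even integers, and let $\mu$ be any integer. There is $w\in W$ such that $z=u_t+w+r$ satisfies
\[ z^2=\lambda,\qquad z\cdot z'=\mu,\qquad (2z'-z''-z)^2=\nu . \]
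\end{lemma}

\begin{proof}
Given the first two equations, the third prescribes $z\cdot z''$. The prescribed value is an integer, since $L$ is even. Up to integers independent of $w$, the numbers $\frac12z^2$, $z\cdot z'$ and $z\cdot z''$ are $w\cdot u_t$, $w\cdot u_{t+\epsilon}$ and $w\cdot u_{t+2\epsilon}$. These can be chosen freely.
\end{proof}

\begin{theorem}\label{existence}
Let $k\geq22$, $g\geq0$ and $q\geq0$ be integers, and let $\lambda',\lambda''>q/2$ be even integers. Let $R'\subset R$ be a sublattice of finite index. There is an allowable polygon $(\xi_1,\dots,\xi_k)$, with $\xi_t$ of type $t$, such that
\[ L_\xi=U^3\oplus R',\qquad g(\xi)=g,\qquad P=2k+60+\lambda'+\lambda'',\qquad Q=58+q . \]
\end{theorem}

\begin{proof}
Begin with the six vectors
\begin{align*}
\xi_3&=u_3+v_3, & \xi_6&=-u_3-v_3-v_4-v_5,\\
\xi_4&=u_4+2v_3+v_4, & \xi_7&=-u_4-v_4-v_5,\\
\xi_5&=u_5-3v_3+v_5, & \xi_8&=-u_5+4v_3-v_5 .
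\end{align*}
Each has square $2$, and the products of consecutive ones are $2,0,2,1,1$. The corners
\begin{align*}
C_4&=-u_3+2u_4-u_5+6v_3+2v_4-v_5, & C_5&=u_3-u_4+2u_5-7v_3+3v_5,\\
C_6&=-2u_3+u_4-u_5+v_3-v_4-2v_5, & C_7&=u_3-2u_4+u_5-3v_3-v_4
\end{align*}
all have square $-2$. The six vectors generate $U^3$, because
\[ \xi_5+\xi_8=v_3,\qquad \xi_4+\xi_7=2v_3-v_5,\qquad \xi_3+\xi_6=-v_4-v_5 . \]

Let $r_1,r_2,r_9,\dots,r_{22}$ be a basis of $R'$, and put $r_t=0$ for $t>22$. Use Lemma~\ref{extend} to construct $\xi_9,\dots,\xi_k$ in turn, and then $\xi_2$ and $\xi_1$. We take $r_t$ as the $R$-component of $\xi_t$, and we prescribe
\begin{gather*}
\xi_1^2=\xi_k^2=22,\qquad \xi_2^2=\xi_{k-1}^2=14,\qquad \xi_1\cdot\xi_2=\xi_{k-1}\cdot\xi_k=26,\\
\xi_{10}^2=\lambda',\qquad \xi_{11}^2=\lambda'',\qquad \xi_{10}\cdot\xi_{11}=q,\qquad C_9^2=2g-2 .
\end{gather*}
For all remaining choices we take $\xi_t^2=2$, $\xi_t\cdot\xi_{t+1}=0$ and $C_t^2=-2$. This fixes $C_t^2$ for $2\leq t\leq k-1$. At the two ends we find
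\[ C_1^2=C_k^2=4\cdot22-4\cdot26+14=-2 . \]

The components in $\langle u_3,u_4,u_5\rangle$ show that every edge is nonzero and every corner is primitive. The numbers $\xi_t\cdot C_t=2\xi_t^2-\xi_{t-1}\cdot\xi_t-\xi_t\cdot\xi_{t+1}$ are
\[ 18,\ 2,\ 2,\ 2,\ 2,\ 1,\ 2,\ 3,\ 4,\ 2\lambda'-q,\ 2\lambda''-q,\ 4,\ \dots,\ 4,\ 2,\ 18, \]
and they are all positive. So the polygon is allowable. The values of $L_\xi$, $g(\xi)$, $P$ and $Q$ can be read off from the construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $R$ has rank $16$, it has a sublattice $R'$ with $R/R'\cong G$. Apply Theorem~\ref{existence} with $k=b+21$, $q=0$ and $\lambda'=\lambda''=2$, and then Theorem~\ref{topology}. Varying $G$ gives infinitely many homotopy types.
\end{proof}

\begin{remark}
The relation \eqref{comm} can be seen in these polygons. For $12\leq t\leq k-3$, the vectors $\xi_t,\xi_{t+1}$ are orthogonal, have square $2$, and span a primitive sublattice. So an oriented isometry $\phi$ takes $(\xi_{12},\xi_{13})$ to $(\xi_{k-3},\xi_{k-2})$, and
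\[ C_{13}+\dots+C_{k-3}=e_{12}-\phi(e_{12}). \]
However large $k$ is, this stretch of singular levels begins and ends with the same symplectic K3 surface and the same Euler class. Two orthogonal classes of positive square cannot be K\"ahler for one complex structure, so this is a point at which the construction leaves K\"ahler geometry.
\end{remark}

\subsection{Further constructions}

We now specialize to $k=22$, where the vertices can be taken to form a basis of $L$.

\begin{proof}[Proof of Theorem~\ref{second}]
\textbf{Existence.} Write $b_3(M)=2g$, and put
\[ P=\frac{4d-p-1104}{12},\qquad Q=d-2P=\frac{2d+p+1104}{6}. \]
By Theorem~\ref{wall}, $P$ is an even integer, so $Q$ is an integer. We have $2P+Q=d$ and $-1104-4(P-Q)=p$. The two inequalities in the hypothesis say that $Q\geq58$ and $P-Q\geq50$.

Let $q=Q-58$. Let $\lambda'$ be the least even integer greater than $q/2$, and let $\lambda''=P-104-\lambda'$. Since $\lambda'\leq q/2+2$ and $P-104\geq q+4$, the even integer $\lambda''$ is greater than $q/2$. Theorem~\ref{existence}, with $k=22$ and $R'=R$, gives an allowable polygon $\xi$ with these values of $P$, $Q$ and $g$, and with $L_\xi=L$. By Theorems~\ref{topology} and~\ref{wall}, the pair $(M_\xi,[\omega])$ is diffeomorphic to $(M,x)$.

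\smallskip
\noindent\textbf{Infinitely many forms.} Form $M_\xi$ using $j=20$. Choose $f\in W$ with $f\cdot u_{20}=f\cdot u_{21}=0$ and $f\cdot u_{22}=1$. Since $u_{19}=-u_{22}$, we have
\[ f\cdot\xi_{20}=f\cdot\xi_{21}=0,\qquad f\cdot C_{20}=1,\qquad f\cdot C_{21}=-1 . \]
Choose $y\in r_1+W$ orthogonal to $\xi_{20}$ and $\xi_{21}$. Then $f^2=f\cdot y=0$ and $y^2=r_1^2\neq0$. For $n\in\Z$, consider the Eichler transvection
\[ \phi_n(z)=z+n(z\cdot y)f-n(z\cdot f)y-\tfrac12n^2y^2(z\cdot f)f . \]
It is an isometry of $L$ fixing $\xi_{20}$ and $\xi_{21}$. It is oriented, because the same formula with real $n$ connects it to the identity.

Let $\xi^{(n)}$ be obtained from $\xi$ by replacing $\xi_{22}$ with $\phi_n(\xi_{22})$. Its corners are $C_1,\dots,C_{20},\phi_n(C_{21}),\phi_n(C_{22})$. It is allowable, and has the same $P$, $Q$ and $g$. The span of $\xi_1,\dots,\xi_{21}$ contains $U^3$ and $r_1$, hence $f$ and $y$. So the vertices of $\xi^{(n)}$ still generate $L$. As before, $M_{\xi^{(n)}}$ gives a symplectic form $\omega_n$ on $M$ with $[\omega_n]=x$ and $c_1=0$.

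By Theorem~\ref{tolman}, $\phi_n$ is induced by a symplectomorphism of the K3 surface along which the sum is formed, and it preserves the Euler class $e_{20}$. We may therefore construct $M_{\xi^{(n)}}$ from the same two pieces $Z_\pm$ as $M_\xi$, changing only the gluing map. Proposition~\ref{lines} gives
\[ N(M,\omega_n)=a_-+a_++C_{20}\cdot\phi_n(C_{21}), \]
with $a_\pm$ independent of $n$. This is a quadratic polynomial in $n$ with leading coefficient $\frac12y^2\neq0$, so it takes infinitely many values. Since $H_2(M)\cong\Z$, the number $N$ is the genus zero invariant of the generator of positive area. It is thus preserved by deformation equivalence, and the theorem follows.
\end{proof}

\begin{corollary}
Every simply connected spin $6$-manifold with $H_2\cong\Z$ and $x^3\geq300$ is homotopy equivalent to a symplectic Calabi--Yau manifold.
\end{corollary}

\begin{proof}
All triples $(b_3,d,p)$ with $b_3$ even and $4d\equiv p\pmod{24}$ occur in Theorem~\ref{wall}, and changing $p$ by a multiple of $48$ does not change the homotopy type; see \cite{Wall, OV}. For $d\geq300$, the interval in Theorem~\ref{second} meets every residue class modulo $48$.
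\end{proof}

\subsection{Final remarks}\

\smallskip
\noindent\textbf{Comparison with K\"ahler manifolds.} A K\"ahler threefold with the Betti numbers of $\CP^3$ has $c_1c_2=24$. By Yau's inequality it is Fano, so its degree $x^3$ is at most $22$ \cite{IP}. The manifolds of Theorem~\ref{second} have $d\geq274$. Those with $b_3=0$ thus form an infinite family of simply connected symplectic manifolds with the rational cohomology of $\CP^3$, none of which is homotopy equivalent to a K\"ahler manifold. Note also that the forms $\omega_n$ on a given $M$ have homotopic almost complex structures, since on a simply connected $6$-manifold these are classified by $c_1$.

\smallskip
\noindent\textbf{The remaining range.} We have not tried to optimize the constants in Theorem~\ref{second}. Some restriction is inherent in the method, since every allowable polygon gives $p_1[\omega]<0$. In particular, we do not decide whether $\CP^3$ itself has a symplectic form with $c_1=0$. For $b_2\geq2$ we have prescribed the homology groups but not the cup product, and it remains to be seen which cubic forms occur.

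\end{document}
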